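\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,bm}
\newtheorem{Th}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{co}{Corollary}
\newtheorem{pr}{Property}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bX}{\bm X}
\newcommand{\bS}{\bm S}
\newcommand{\bN}{\bm N}
\newcommand{\bV}{\bm V}
\newcommand{\bY}{\bm Y}
\newcommand{\Rs}{R_{\rm sum}}
\newcommand{\Rb}[1]{R_{\rm BT}^{(#1)}}
\newcommand{\Ra}[1]{R_{*}^{(#1)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Distributed Source Coding of Three Correlated Gaussian Sources beyond the Berger--Tung Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $L$ correlated Gaussian sources are encoded separately and that each must be reproduced within its own mean squared error. The Berger--Tung inner bound gives the minimum sum rate when $L=2$. For $L\geq3$, earlier work has given sufficient conditions for its tightness. We prove that for every $L\geq 3$ the bound is not tight in general. This holds for arbitrary auxiliary random variables with time sharing, for the $k$-letter extension with any fixed $k$, and even when a K\"orner--Marton layer is added. We exhibit three sources, two of them very close, for which lowering one distortion level by $\theta$ costs an additional rate $\theta^{1+o(1)}$ in each of those bounds, whereas the true cost is $\theta^{2+o(1)}$. To bound all test channels at once we use Oohama's converse technique for Gaussian remote sources. In the better code, two encoders compute the same quantization layers and decide separately which of them to transmit.
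\end{abstract}

\section{Introduction}

In distributed source coding, correlated sources are compressed at separate places and reproduced at one decoder. Slepian and Wolf \cite{sw} solved the lossless problem. For lossy reproduction, Berger \cite{bt} and Tung \cite{syt} combined separate quantization with Slepian--Wolf binning. Their inner bound remains the standard one, and a basic question is when it is tight.

This question has been studied most for Gaussian sources under mean squared error. For two encoders, Oohama \cite{oh97} and Wagner {\it et al.} \cite{wtv} proved that the bound is tight. For three or more encoders, conditions under which it gives the minimum sum rate were found in \cite{wtv}--\cite{oh10}. They include symmetry, low distortion and weak dependence; see \cite{csx} for a recent account. These works leave open whether the Berger--Tung sum rate is optimal for all Gaussian sources.

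Two ways of improving on the bound are known in related problems. The first uses algebraic codes, following K\"orner and Marton \cite{km}. Krithivasan and Pradhan \cite{kp} showed that lattices can outperform Gaussian test channels when two encoders must convey the difference of their sources; see also \cite{wl}, \cite{sp3}. If the difference is regarded as a third source, their result concerns the face $R_3=0$ of the rate region. It does not concern the minimum sum rate, because the third encoder could describe the difference by itself. The second way exploits common components of discrete sources, as in Wagner {\it et al.} \cite{wka}, or nearly common ones, as in Shirani and Pradhan \cite{sp1}, \cite{sp2}.

In this paper we show that the Berger--Tung sum rate is not optimal for three Gaussian sources, which is the smallest possible number. It is not enough for this purpose to beat Gaussian test channels, since other test channels might do better. We therefore prove a lower bound valid for all test channels. It also covers each fixed multi-letter extension and an added K\"orner--Marton layer. We then construct a code whose rate is below that bound.

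The lower bound rests on the idea behind Oohama's outer bound for correlated Gaussian remote sources \cite{oh09}. There the rate is split into the information about the remote source and the rates $r_i$ that the encoders spend given the remote source. The distortion controls the first part, and the entropy power inequality shows that an encoder with small $r_i$ conveys little. Oohama applies this to codes in order to find matching conditions. We apply it to the inner bound. When the rate is nearly minimal, all $r_i$ are small, and the encoders are then unable to reveal much about a quantity that two of them know only jointly.

Section II formulates the problem and recalls what is known. Section III states the results, and Section IV evaluates them for an example. The lower and upper bounds are derived in Section V and compared in Section VI. Section VII concludes.

\section{Problem Statement and Previous Results}

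\subsection{Formal Statement of Problem}

All logarithms are natural. Let $\Lambda=\{1,\ldots,L\}$, and let $X^L=(X_1,\ldots,X_L)$ be a zero mean Gaussian vector with positive definite covariance matrix $\Sigma$. A bold letter denotes a block of independent copies, for example $\bX_i=(X_{i,1},\ldots,X_{i,n})$. We write $\bX^L=(\bX_1,\ldots,\bX_L)$.

A code of length $n$ consists of encoders $\varphi_i:\mathbb R^n\to\{1,\ldots,M_i\}$, $i\in\Lambda$, and a decoder that maps $(\varphi_i(\bX_i))_{i\in\Lambda}$ to estimates $\hat\bX_1,\ldots,\hat\bX_L$. Fix a positive vector $D^L=(D_1,\ldots,D_L)$. A sum rate $R$ is {\it admissible} if, for every $\gamma>0$ and all large $n$, some code satisfies
\[
\frac1n\sum_{i\in\Lambda}\log M_i\leq R+\gamma,\qquad
\frac1n\E\|\bX_i-\hat\bX_i\|^2\leq D_i+\gamma,\quad i\in\Lambda .
\]
The smallest admissible sum rate is denoted by $\Rs(\Sigma,D^L)$.

\subsection{Previous Results}

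Let $\bX^L$ be a block of length $k$. A {\it $k$-letter test system} is a collection $(T,U^L)$ of random variables, with values in standard Borel spaces, such that $T$ is independent of $\bX^L$ and
\begin{equation}
P_{U^L|\bX^L,T}=\prod_{i\in\Lambda}P_{U_i|\bX_i,T}.
\label{eq:prod}
\end{equation}
For any random variable $W$, set $d_i(W)=\frac1k\E\|\bX_i-\E[\bX_i|W]\|^2$. The $k$-letter Berger--Tung sum rate is
\[
\Rb{k}(\Sigma,D^L)=\inf\Big\{\frac1kI(\bX^L;U^L|T):\ d_i(T,U^L)\leq D_i,\ i\in\Lambda\Big\},
\]
where the infimum runs over all $k$-letter test systems. The usual bound, with time sharing and unrestricted auxiliary variables, is $\Rb1$.

\begin{Th}[Berger \cite{bt} and Tung \cite{syt}]\label{th:bt}
For every $k$, $\Rs(\Sigma,D^L)\leq\Rb{k}(\Sigma,D^L)$.
\end{Th}

\begin{Th}[Wagner {\it et al.} \cite{wtv}]\label{th:wtv}
If $L=2$, then $\Rs(\Sigma,D^2)=\Rb1(\Sigma,D^2)$ for all $\Sigma$ and $D^2$.
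\end{Th}

For general $L$, Wagner {\it et al.} \cite{wtv} proved equality for positively correlated symmetric sources with equal distortions. Wang {\it et al.} \cite{wcw} gave a semidefinite condition for equality, which holds for every $\Sigma$ at low distortion. Yang {\it et al.} \cite{yzx} weakened that condition. For remote sources under a sum distortion constraint, Oohama \cite[Theorem 4]{oh09} proved that the inner bound is tight below an explicit distortion level.

\section{Main Results}

\subsection{Definition of Functions and their Properties}

Our lower bound applies to a function that is no larger than $\Rb k$. Define
\[
\Ra{k}(\Sigma,D^L)=\inf\Big\{\frac1kI(\bX^L;U^L|T)+\frac2kI(\bX^L;Z|T,U^L):\ d_i(T,U^L,Z)\leq D_i,\ i\in\Lambda\Big\}.
\]
Here $(T,U^L)$ is a $k$-letter test system and $Z$ is any further random variable. Thus $Z$ may depend on all the sources, but its information is charged twice. A constant $Z$ gives $\Ra k\leq\Rb k$.

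We do not claim that $\Ra k$ is admissible. Its purpose is to account for two-layer schemes of the K\"orner--Marton type \cite{km}, \cite{ah}, \cite{sp3}. In such a scheme, two or more encoders also generate elements $Z_i$ of a finite abelian group from $(\bX_i,T,U_i)$, and the decoder recovers their sum $Z$. Each of these encoders pays an additional $H(Z|T,U^L)-H(Z_i|\bX_i,T,U_i)$. Adding an independent term cannot lower entropy, so
\[
H(Z|T,U^L)-H(Z_i|\bX_i,T,U_i)\geq H(Z|T,U^L)-H(Z|\bX^L,T,U^L)=I(\bX^L;Z|T,U^L).
\]
Hence every sum rate of this form is at least $\Ra k$.

\begin{pr}\label{pr:cont}
For each $k$, the functions $\Rb k$ and $\Ra k$ have the following properties.
\begin{itemize}
\item[a)] They are finite, nonincreasing and convex in $D^L$.
\item[b)] They are jointly continuous in $(\Sigma,D^L)$.
\end{itemize}
\end{pr}

The proof is in Appendix A. We next define the sources. Fix $\sigma^2>1$. Let $S,N_1,N_2$ be independent zero mean Gaussian variables with variances $\sigma^2,1,1$, and put $N=N_1+N_2$. For $\varepsilon>0$, let
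\begin{equation}
X_1=S,\qquad X_2=S-\varepsilon N_1,\qquad X_3=S+N.
\label{eq:src}
\end{equation}
Their covariance matrix $\Sigma_\varepsilon$ has determinant $\sigma^2\varepsilon^2>0$. For $0<\theta<1$, set
\[
D_\theta=(1,\,1,\,3-\theta),\qquad R_0=\tfrac12\log\sigma^2 .
\]
The rate $R_0$ is needed for the first constraint alone. A description of $S$ at that rate reproduces $X_3$ with distortion $3$. We study the additional rate needed to reach $3-\theta$. Define
\[
B(\theta)=\sigma\sqrt{2\log\frac{8\sigma^2}{\theta}},\qquad
K(\theta)=12+8\big(1+\sqrt{\sigma^2+2}\big)B(\theta),\qquad
\theta_m=\frac1{10}\sqrt{\frac{1-\sigma^{-2}}{m}} .
\]

\subsection{Results}

Our main result is the following.

\begin{Th}\label{th:main}
For every $L\geq3$ and every $k\geq1$, there is a nonempty open set of pairs $(\Sigma,D^L)$ on which
\[
\Rs(\Sigma,D^L)<\Ra k(\Sigma,D^L)\leq\Rb k(\Sigma,D^L).
\]
\end{Th}

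Together with Theorem \ref{th:wtv}, this shows that the Berger--Tung sum rate is optimal for all Gaussian sources and distortion levels if and only if $L\leq2$. The proof, given in Section VI, compares the next two theorems. The first says that, for fixed $k$, the additional rate is almost linear in $\theta$.

\begin{Th}\label{th:low}
Let $k\geq1$, $0<\theta<1$ and $0<\varepsilon\leq\{\theta/(24kB(\theta))\}^{3/2}$. Then
\[
\frac{\theta}{kK(\theta)}\leq\Ra k(\Sigma_\varepsilon,D_\theta)-R_0\leq\Rb k(\Sigma_\varepsilon,D_\theta)-R_0\leq\frac12\log\frac1{1-\theta}.
\]
\end{Th}

The second says that the true additional rate is almost quadratic.

\begin{Th}\label{th:up}
\begin{itemize}
\item[a)] For all $\varepsilon>0$ and $0<\theta<1$, we have $\Rs(\Sigma_\varepsilon,D_\theta)-R_0\geq\theta^2/(64\sigma^2)$.
\item[b)] For each integer $m\geq\sigma^2$ there is $\varepsilon_m>0$ such that, for $0<\varepsilon\leq\varepsilon_m$ and $0<\theta\leq\theta_m$,
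\[
\Rs(\Sigma_\varepsilon,D_\theta)-R_0\leq\Rb{m^2}(\Sigma_\varepsilon,D_\theta)-R_0\leq\frac1m\Big\{\frac{\sigma^2}4+\log(128\sigma^2m)\Big\}.
\]
\end{itemize}
\end{Th}

Both theorems are proved in Section V. Taking $m=\lfloor(1-\sigma^{-2})/(100\theta^2)\rfloor$ in them gives the two exponents.

\begin{co}\label{co:exp}
Fix $\sigma^2>1$ and $k\geq1$. There are constants $c,C>0$ such that, for every small $\theta$ and every $\varepsilon$ below a positive threshold depending on $\theta$,
\begin{align*}
c\,\theta^2&\leq\Rs(\Sigma_\varepsilon,D_\theta)-R_0\leq C\,\theta^2\log(1/\theta),\\
\frac{c\,\theta}{\sqrt{\log(1/\theta)}}&\leq\Ra k(\Sigma_\varepsilon,D_\theta)-R_0\leq\Rb k(\Sigma_\varepsilon,D_\theta)-R_0\leq C\,\theta .
\end{align*}
\end{co}

Since $\sigma^2>1$ is arbitrary, the gap occurs near every positive value of the sum rate. It also occurs in the model of \cite{oh09}, where encoder $i$ observes a remote source $\tilde X_i$ through independent Gaussian noise and the constraint is on the sum of the errors in $\tilde X_1,\ldots,\tilde X_L$.

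\begin{co}\label{co:remote}
For every $L\geq3$ and $k\geq1$ there are Gaussian remote sources with positive definite covariance matrix, a common noise variance $s>0$, and a sum distortion level, for which the minimum sum rate is strictly below the $k$-letter Berger--Tung sum rate. There is also such an example with $s=0$.
\end{co}

The proof is in Section VI. In particular, the matching result \cite[Theorem 4]{oh09} cannot be extended to all sources and distortion levels.

\section{Computation of the Bounds}

Take $\sigma^2=2$. Then
\[
\Sigma_\varepsilon=\begin{bmatrix}2&2&2\\2&2+\varepsilon^2&2-\varepsilon\\2&2-\varepsilon&4\end{bmatrix},\qquad
K(\theta)=12+48\sqrt{\log\frac{16}\theta},\qquad\theta_m=\frac1{\sqrt{200m}} .
\]
For $m=5\cdot10^{11}$ we have $\theta_m=10^{-7}$, $K(\theta_m)<221$ and $\frac12+\log(256m)<33$. Hence, at the distortion vector $(1,1,3-10^{-7})$ and for all small $\varepsilon$,
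\[
\Rs-\tfrac12\log2<6.6\cdot10^{-11},\qquad\Rb1-\tfrac12\log2>4.5\cdot10^{-10}.
\]
We have not tried to optimize these constants.

The theorems also limit how fast $\Rb k$ can approach $\Rs$ uniformly in the source. Let $m=\lceil10^7k^2\log^3k\rceil$ and $\theta=\theta_m$, and let $k\to\infty$. The lower bound in Theorem \ref{th:low} is asymptotic to $(48\sqrt{2\cdot10^9})^{-1}(k\log k)^{-2}$, and this coefficient exceeds $4.6\cdot10^{-7}$. The upper bound in Theorem \ref{th:up} is asymptotic to $2\cdot10^{-7}(k\log k)^{-2}$. So for each large $k$ there are three sources with $\Rb k-\Rs\geq2\cdot10^{-7}(k\log k)^{-2}$.

\section{Derivation of Lower and Upper Bounds}

Throughout this section the sources are those of (\ref{eq:src}) and blocks have length $k$.

\subsection{Derivation of the Lower Bounds}

We use two remote sources. For encoder 3 the remote source is $\bS$. For encoders 1 and 2 it is
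\[
\bX_0=\bS+\tau\bN_0,\qquad0<\tau\leq1,
\]
where $\bN_0$ is standard Gaussian and independent of all other variables. Artificial remote sources were used for the direct problem in \cite{wtv}, \cite{wcw} to make the observations conditionally independent. Here we take $\tau$ much larger than $\varepsilon$, so that $\bX_1$ and $\bX_2$ stay strongly correlated given $\bX_0$.

The first lemma splits the rate.

\begin{lm}\label{lm:split}
Let $W$ be any random variable with $d_1(W)\leq1$, $d_3(W)\leq3-\theta$ and $\frac1kI(\bX^3;W)=R_0+\eta<\infty$. Put $\hat\bN=\E[\bN|W]$. Then
\begin{align}
\tfrac1kI(\bX^3;W|\bS)&\leq\eta,\label{eq:s1}\\
\tfrac1kI(\bX^3;W|\bX_0)&\leq\eta+\tau^2/2,\label{eq:s2}\\
\tfrac1k\E\|\hat\bN\|^2&\leq4\eta,\label{eq:s3}\\
\theta&\leq4\eta+\tfrac2k\E\ip{\bS}{\hat\bN}.\label{eq:s4}
\end{align}
\end{lm}

\begin{IEEEproof}
If a block of independent Gaussian variables of variance $v$ can be estimated from $W$ with error $v'$ per letter, then its mutual information with $W$ is at least $\frac k2\log(v/v')$. We use this three times.

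Write $d_1=d_1(W)$, $\rho=\frac1kI(\bX^3;W|\bS)$ and $\mu=\frac1k\E\|\hat\bN\|^2$. By the chain rule,
\begin{equation}
\eta=\tfrac1kI(\bS;W)-R_0+\rho\geq\tfrac12\log\tfrac1{d_1}+\rho\geq\tfrac12(1-d_1)+\rho,
\label{eq:budget}
\end{equation}
which gives (\ref{eq:s1}). The Markov chain $\bX_0\to\bX^3\to W$ gives $I(\bX^3;W|\bX_0)=I(\bX^3;W)-I(\bX_0;W)$, and
\[
\tfrac1kI(\bX_0;W)\geq\tfrac12\log\frac{\sigma^2+\tau^2}{1+\tau^2}\geq R_0-\frac{\tau^2}2 .
\]
This proves (\ref{eq:s2}). Since $\bN$ is independent of $\bS$, we have $\rho\geq\frac1kI(\bN;W)\geq\frac12\log\frac2{2-\mu}\geq\mu/4$, which proves (\ref{eq:s3}). Finally, orthogonality gives
\[
d_3(W)=d_1+(2-\mu)-\tfrac2k\E\ip{\bS}{\hat\bN}.
\]
By (\ref{eq:budget}), $(1-d_1)+\mu\leq2(\eta-\rho)+4\rho\leq4\eta$, and (\ref{eq:s4}) follows.
\end{IEEEproof}

For a test system with $I(\bX^3;U^3|T)<\infty$, define the rates given the remote sources by
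\[
r_i=\tfrac1kI(\bX_i;U_i|\bX_0,T)\quad(i=1,2),\qquad r_3=\tfrac1kI(\bX_3;U_3|\bS,T).
\]
The next lemma is the one-encoder case of Oohama's inequality \cite[Corollary 3]{oh09}. Appendix B contains its short proof for randomized test channels.

\begin{lm}[Oohama \cite{oh09}]\label{lm:oh}
We have $\frac1kI(\bS;U_3|T)\leq\frac12\log\big\{1+\frac{\sigma^2}2(1-{\rm e}^{-2r_3})\big\}$. Consequently,
\[
\tfrac1kI(\bX_3;U_3|T)\leq(1+\sigma^2/2)\,r_3 .
\]
\end{lm}

Encoders 1 and 2 know $N_1=(X_1-X_2)/\varepsilon$ jointly, but each alone knows almost nothing about it. The following lemma is the main step. Its bound is of the order of the rates, while Pinsker's inequality alone would give their square root.

\begin{lm}\label{lm:core}
Let $\phi$ be a function of $(T,U_1,U_2)$ with $|\phi|\leq B$. Then, for $1\leq t\leq k$,
\[
\big|\E[N_{1,t}\,\phi]\big|\leq B\Big(2k\sqrt{r_1r_2}+\frac{\sqrt2\,\varepsilon}\tau\Big).
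\]
\end{lm}

The proof is in Appendix C.

\begin{IEEEproof}[Proof of Theorem \ref{th:low}]
For the last inequality, let $U_2,U_3$ be constant and let $U_1$ be the output of the Gaussian test channel with $d_1=1-\theta$. Then $d_2=1-\theta+\varepsilon^2\leq1$ and $d_3=3-\theta$, and the rate is $R_0+\frac12\log\frac1{1-\theta}$.

For the first inequality, take any $(T,U^3,Z)$ that is feasible in the definition of $\Ra k(\Sigma_\varepsilon,D_\theta)$ and has finite cost $R_0+\delta$. Set
\[
W=(T,U^3,Z),\qquad W'=(T,U_1,U_2),\qquad z=\tfrac1kI(\bX^3;Z|T,U^3),\qquad\tau=\varepsilon^{1/3}\leq 1.
\]
Lemma \ref{lm:split} applies with $\eta=\delta-z$, and $0\leq\eta\leq\delta$. By (\ref{eq:s1}) and (\ref{eq:s2}),
\begin{equation}
r_1,r_2\leq\delta+\tau^2/2,\qquad r_3\leq\delta-z .
\label{eq:r}
\end{equation}
By (\ref{eq:prod}), $I(\bX^3;U_3|W')\leq I(\bX^3,U_1,U_2;U_3|T)=I(\bX_3;U_3|T)$. Lemma \ref{lm:oh} therefore gives
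\begin{equation}
\tfrac1kI(\bS;W|W')\leq\tfrac1kI(\bX^3;U_3|W')+z\leq(1+\sigma^2/2)\,\delta .
\label{eq:weak}
\end{equation}

Write $B=B(\theta)$, and let $\bar\bS$ be $\bS$ with each coordinate clipped to $[-B,B]$. Since $(u+B)^2\geq u^2+B^2$ for $u\geq0$,
\begin{equation}
\tfrac1k\E\|\bS-\bar\bS\|^2=2\int_0^\infty u^2\,\frac{{\rm e}^{-(u+B)^2/(2\sigma^2)}}{\sqrt{2\pi\sigma^2}}\,{\rm d}u\leq\sigma^2{\rm e}^{-B^2/(2\sigma^2)}=\frac\theta8 .
\label{eq:clip}
\end{equation}
Put $\bm\phi=\E[\bar\bS|W]$ and $\bm\phi'=\E[\bar\bS|W']$. Their coordinates are bounded by $B$. Both $\hat\bN$ and $\bm\phi'$ are functions of $W$, and $\bN_2$ is independent of $W'$. Hence
\begin{equation}
\E\ip{\bS}{\hat\bN}=\E\ip{\bS-\bar\bS}{\hat\bN}+\E\ip{\bm\phi-\bm\phi'}{\hat\bN}+\E\ip{\bm\phi'}{\bN_1}.
\label{eq:three}
\end{equation}
We bound the three terms in turn. By (\ref{eq:s3}) and (\ref{eq:clip}),
\[
\tfrac1k\E\ip{\bS-\bar\bS}{\hat\bN}\leq2\sqrt{\delta\theta/8}\leq\delta+\theta/8 .
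\]
Pinsker's inequality for $P_{\bS|W}$ and $P_{\bS|W'}$, together with (\ref{eq:weak}), gives
\[
\E(\phi_t-\phi_t')^2\leq2B^2I(\bS;W|W')\leq kB^2(\sigma^2+2)\delta
\]
for each coordinate $t$. With (\ref{eq:s3}) and $\sqrt k\leq k$, we obtain
\[
\tfrac1k\E\ip{\bm\phi-\bm\phi'}{\hat\bN}\leq2kB\sqrt{\sigma^2+2}\;\delta .
\]
Lemma \ref{lm:core} and (\ref{eq:r}) give
\[
\tfrac1k\E\ip{\bm\phi'}{\bN_1}\leq B\big(2k\delta+k\tau^2+\sqrt2\,\varepsilon/\tau\big)\leq kB\big(2\delta+3\varepsilon^{2/3}\big).
\]
Substituting these bounds into (\ref{eq:three}) and then into (\ref{eq:s4}), we have
\[
\theta\leq\Big\{6+4kB\big(1+\sqrt{\sigma^2+2}\big)\Big\}\delta+\frac\theta4+6kB\varepsilon^{2/3}\leq\frac{kK(\theta)}2\,\delta+\frac\theta2 .
\]
The last step uses the assumption on $\varepsilon$. Thus $\delta\geq\theta/(kK(\theta))$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{th:up} a)]
Merging the encoders can only lower the sum rate. By the converse of the rate distortion theorem, $\Rs$ is therefore at least the infimum of $I(X^3;W)$ over all $W$ that meet the three constraints. For such a $W$, (\ref{eq:s3}) and (\ref{eq:s4}) with $k=1$ give $\theta\leq4\eta+4\sigma\sqrt\eta$. If $\eta<\theta^2/(64\sigma^2)$, the right side is less than $\theta/16+\theta/2$, a contradiction.
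\end{IEEEproof}

\subsection{Derivation of the Upper Bound}

To lower the error in $\bX_3$ without changing that in $\bX_1$, we make the reproduction of $\bS$ positively correlated with $\bN_1$. Encoders 1 and 2 compute the same $m$ weak descriptions of $\bS$, which we call layers. Each transmits about half of them. Their choices are arranged so that a layer pointing along $\bN_1$ is more likely to be transmitted by at least one encoder. A layer transmitted by both is paid for only once, by Slepian--Wolf coding.

Running one quantizer of finite length on two nearly equal sources is an idea of Shirani and Pradhan \cite{sp1}, \cite{sp2}. The use of periodic functions to expose a difference is in the spirit of \cite{km}, \cite{kp}.

Fix an integer $m\geq\sigma^2$, so that $m\geq2$, and set $k=m^2$. The next lemma supplies the layers. It is proved in Appendix D.

\begin{lm}\label{lm:quant}
There exist a number $\beta>0$, a finite set $\mathcal V\subset\mathbb R^k$, a random variable $T_0$ independent of the sources, and measurable maps $q_1,\ldots,q_m$ with values in $\mathcal V$, with the following property. To each $(v_1,\ldots,v_m)\in\mathcal V^m$ one can assign orthonormal vectors $e_1,\ldots,e_m$ with $v_j\in{\rm span}(e_1,\ldots,e_j)$, so that $\bV_j=q_j(\bS,T_0)$ and their assigned vectors satisfy
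\begin{align}
\frac1kH(\bV_J|J,T_0)&<R_0+\frac1m\Big\{\frac{\sigma^2}4+\log(32\sigma^2m)\Big\},\label{eq:q1}\\
\frac1k\E\Big\|\bS-\beta\sum_{j\in J}\bV_j\Big\|^2&<1,\label{eq:q2}\\
\frac\beta k\sum_{j=1}^m\E\ip{\bV_j}{e_j}&>\frac{20}3\theta_m .\label{eq:q3}
\end{align}
Here $\bV_J=(\bV_j)_{j\in J}$, and the random set $J$ is independent of $(\bS,T_0)$ and contains each $j\in\{1,\ldots,m\}$ independently with probability $3/4$.
\end{lm}

\begin{IEEEproof}[Proof of Theorem \ref{th:up} b)]
By Theorem \ref{th:bt} and monotonicity in $\theta$, it suffices to construct a $k$-letter test system for $\theta=\theta_m$.

{\it The test system.} For $1\leq j\leq m$, let $\Theta_j$ be uniform on $[0,2\pi)$ and let $A_j,A_j'$ be uniform on $[-1,1]$. These variables are independent of each other, of $T_0$ and of the sources. Let $T$ consist of them and $T_0$.

Encoder 1 computes $\bV_j=q_j(\bX_1,T_0)$ and the assigned vectors $e_j$. Encoder 2 computes $\bV_j'=q_j(\bX_2,T_0)$ and the assigned vectors $e_j'$. They form the bits
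\[
F_j=\mathbf 1\Big\{\cos\Big(\Theta_j+\frac{\ip{\bX_1}{e_j}}\varepsilon\Big)>A_j\Big\},\qquad
F_j'=\mathbf 1\Big\{\sin\Big(\Theta_j+\frac{\ip{\bX_2}{e_j'}}\varepsilon\Big)>A_j'\Big\}.
\]
Set $U_1=(F_j,F_j\bV_j)_{j=1}^m$ and $U_2=(F_j',F_j'\bV_j')_{j=1}^m$, and let $U_3$ be constant. All three sources are estimated by
\[
\hat\bS=\beta\sum_{j=1}^m\big\{F_j\bV_j+(1-F_j)F_j'\bV_j'\big\}.
\]
Given $T$, each $U_i$ is a function of $\bX_i$ with finitely many values. For this system, Theorem \ref{th:bt} is simply the Slepian--Wolf theorem with time sharing.

{\it Agreement of the layers.} Define $\tilde F_j$, $\tilde U_2$ and $\tilde\bS$ like $F_j'$, $U_2$ and $\hat\bS$, but with $(\bV_j,e_j)$ in place of $(\bV_j',e_j')$. For a Borel set $\mathcal A\subseteq\mathbb R^k$, continuity of translations in $L^1_{\rm loc}$ gives
\[
\E\big|\mathbf 1_{\mathcal A}(\bS)-\mathbf 1_{\mathcal A}(\bS-h)\big|\to0\quad\text{as }h\to0 .
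\]
Apply this to the finitely many level sets of $q_j(\cdot,T_0)$ with $h=\varepsilon\bN_1$, and average over $(T_0,\bN_1)$ by bounded convergence. We find that $\Pr\{\bV_j'=\bV_j\text{ for all }j\}\to1$ as $\varepsilon\to0$. The set $\mathcal V$ is finite and does not depend on $\varepsilon$. By Fano's inequality and boundedness,
\begin{equation}
H(U_2|\tilde U_2)\to0,\qquad\E\|\hat\bS-\tilde\bS\|^2\to0\qquad(\varepsilon\to0).
\label{eq:agree}
\end{equation}

{\it The set of transmitted layers.} Put $G_j=\ip{\bN_1}{e_j}$ and $\Phi_j=\Theta_j+\ip{\bS}{e_j}/\varepsilon\pmod{2\pi}$. Given $(\bS,T_0)$, the vectors $e_j$ are fixed and orthonormal. Hence the $4m$ variables $G_j,\Phi_j,A_j,A_j'$ are independent of each other and of $(\bS,T_0)$, with $G_j$ standard Gaussian and $\Phi_j$ uniform. Moreover,
\[
F_j=\mathbf 1\{\cos\Phi_j>A_j\},\qquad\tilde F_j=\mathbf 1\{\sin(\Phi_j-G_j)>A_j'\}.
\]
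Let $J=\{j:F_j=1\text{ or }\tilde F_j=1\}$, so that $\tilde\bS=\beta\sum_{j\in J}\bV_j$. Then
\[
\Pr\{j\in J\,|\,G_j\}=1-\E\Big[\frac{1-\cos\Phi_j}2\cdot\frac{1-\sin(\Phi_j-G_j)}2\,\Big|\,G_j\Big]=\frac34+\frac18\sin G_j .
\]
Thus $J$ is a random set as in Lemma \ref{lm:quant}. In addition,
\begin{equation}
\E[G_j\mathbf 1\{j\in J\}]=\tfrac18\E[G_j\sin G_j]=\tfrac18{\rm e}^{-1/2},\qquad\E[G_i\mathbf 1\{j\in J\}]=0\quad(i\neq j).
\label{eq:bias}
\end{equation}

{\it Distortions.} We have $\ip{\bN_1}{\bV_j}=\sum_{i\leq j}G_i\ip{\bV_j}{e_i}$, and $\bN_2$ is independent of $\tilde\bS$. By (\ref{eq:bias}) and (\ref{eq:q3}),
\[
\frac2k\E\ip{\bN}{\tilde\bS}=\frac{{\rm e}^{-1/2}}4\cdot\frac\beta k\sum_{j=1}^m\E\ip{\bV_j}{e_j}>\frac53{\rm e}^{-1/2}\theta_m>\theta_m .
\]
Together with (\ref{eq:q2}), this gives
\[
\tfrac1k\E\|\bX_1-\tilde\bS\|^2<1,\qquad
\tfrac1k\E\|\bX_3-\tilde\bS\|^2=\tfrac1k\E\|\bS-\tilde\bS\|^2+2-\tfrac2k\E\ip{\bN}{\tilde\bS}<3-\theta_m .
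\]
Neither of these two errors depends on $\varepsilon$. Also $\frac1k\E\|\bX_2-\bX_1\|^2=\varepsilon^2$. By (\ref{eq:agree}), $\hat\bS$ meets all three constraints when $\varepsilon$ is small.

{\it Rate.} The pair $(U_1,\tilde U_2)$ is determined by the $2m$ bits $F_j,\tilde F_j$ and by $\bV_J$. Hence
\[
I(\bX^3;U^3|T)\leq H(U_1,\tilde U_2|T)+H(U_2|\tilde U_2)\leq m\log4+H(\bV_J|J,T_0)+H(U_2|\tilde U_2).
\]
Divide by $k=m^2$. By (\ref{eq:agree}) and the strict inequality (\ref{eq:q1}), the asserted bound holds for all small $\varepsilon$.
\end{IEEEproof}

\section{Proofs of the Results on Strict Gaps}

\subsection{Proof of Theorem \ref{th:main}}

Fix $k$ and $\sigma^2>1$. As $m\to\infty$, the quantity $\theta_m/(kK(\theta_m))$ is of order $(m\log m)^{-1/2}$, while the bound in Theorem \ref{th:up} b) is of order $(\log m)/m$. Choose $m$ so that the first exceeds the second. Then choose $\varepsilon$ small enough for both Theorems \ref{th:low} and \ref{th:up}. At $(\Sigma_\varepsilon,D_{\theta_m})$ we have
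\begin{equation}
\Rb{m^2}<\Ra k .
\label{eq:strict}
\end{equation}

If $L>3$, append independent sources $X_4,\ldots,X_L$ of unit variance, with $D_i=1$. This does not increase $\Rb{m^2}$, since $U_4,\ldots,U_L$ may be constant. It does not decrease $\Ra k$ either. Indeed, let $(T,U^L,Z)$ be feasible for the $L$ sources, and put $T'=(T,U_4,\ldots,U_L)$. Then $(T',U^3)$ is a test system for the first three sources, and $(T',U^3,Z)$ meets their constraints. Its cost is no larger, because
\[
I(\bX^3;U^3|T')\leq I(\bX^L;U^L|T),\qquad I(\bX^3;Z|T',U^3)\leq I(\bX^L;Z|T,U^L).
\]

So for each $L\geq3$, (\ref{eq:strict}) holds at some pair $(\Sigma,D^L)$. By Property \ref{pr:cont} b), it holds on a neighborhood of that pair. Theorem \ref{th:bt} completes the proof. \hfill\IEEEQED

\subsection{Proof of Corollary \ref{co:remote}}

By Theorem \ref{th:main}, choose $(\Sigma,D^L)$ such that $R=\Rs(\Sigma,D^L)$ satisfies $\Rb k(\Sigma,D^L)=R+3\kappa$ with $\kappa>0$. By Property \ref{pr:cont} a), there are $\lambda_i\geq0$ such that, for all positive $\tilde D^L$,
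\[
\Rb k(\Sigma,\tilde D^L)\geq R+3\kappa-\sum_i\lambda_i(\tilde D_i-D_i).
\]
Set $w_i=\lambda_i+\kappa/\sum_jD_j$ and $D_0=\sum_iw_iD_i$. If $\sum_iw_i\tilde D_i\leq D_0+\kappa$, then $\sum_i\lambda_i(\tilde D_i-D_i)\leq2\kappa$.

Let encoder $i$ observe $Y_i=\sqrt{w_i}X_i$. The sum rate $R$ is admissible for reproducing $Y^L$ with total error $D_0$. Every $k$-letter test system with total error at most $D_0+\kappa$ has rate at least $R+\kappa$. This proves the case $s=0$.

For $s>0$ below the least eigenvalue of the covariance matrix of $Y^L$, write $Y^L=\tilde X^L+\tilde N^L$. Here the two terms are independent Gaussian vectors and $\tilde N^L$ has covariance matrix $sI_L$. For any estimate, the square roots of the total errors with respect to $Y^L$ and $\tilde X^L$ differ by at most $\sqrt{Ls}$. Take $s$ so small that $\sqrt{D_0}+2\sqrt{Ls}\leq\sqrt{D_0+\kappa}$. At the sum distortion level $(\sqrt{D_0}+\sqrt{Ls})^2$ for $\tilde X^L$, the sum rate $R$ is admissible, and every feasible $k$-letter test system has rate at least $R+\kappa$. \hfill\IEEEQED

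\section{Conclusion}

The Berger--Tung bound gives the sum rate of the quadratic Gaussian problem in general only for $L\leq2$. For three sources, the gap is not closed by non-Gaussian auxiliary variables, by a fixed number of letters, or by a K\"orner--Marton layer. For the family (\ref{eq:src}) with small $\varepsilon$, we have found the true additional rate up to a logarithmic factor.

We have not determined $\Rs$ exactly. Our threshold $\varepsilon_m$ is not explicit, and the source in Theorem \ref{th:main} depends on $k$. We do not know whether one Gaussian source can satisfy $\Rs<\Rb k$ for all $k$ at once.

\appendix

\subsection{Proof of Property \ref{pr:cont}}

Let $F$ be either function. Gaussian test channels show that $F$ is finite, and monotonicity is clear. Convexity follows by including in $T$ an independent choice between two systems. In particular, $F(\Sigma,\cdot)$ is continuous on the positive vectors.

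Suppose that $a^{-1}\Sigma\preceq\Sigma'\preceq a\Sigma$ with $a>1$, and put $b=a^{kL}$. Since $\Sigma'\preceq a\Sigma$ and $|a\Sigma|\leq a^{2L}|\Sigma'|$, the density of a block with covariance $\Sigma'$ is at most $b$ times that of a block with covariance $a\Sigma$.

Take a feasible system for $(a\Sigma,aD^L)$, with joint law $P$. Use the same law of $T$, the same channels and the same estimators with the source $\Sigma'$. The new joint law satisfies $P'\leq bP$, so each error grows by a factor of at most $b$. Writing $D(\cdot\|\cdot)$ for divergence, we also have
\[
I_{P'}(\bX^L;U^L|T)\leq\E_{P'}D(P_{U^L|\bX^L,T}\|P_{U^L|T})\leq b\,I_P(\bX^L;U^L|T).
\]
The same argument applies to $I(\bX^L;Z|T,U^L)$. By scaling, $F(a\Sigma,aD^L)=F(\Sigma,D^L)$. Hence $F(\Sigma',abD^L)\leq bF(\Sigma,D^L)$. The roles of $\Sigma$ and $\Sigma'$ can be exchanged, so for all positive $\tilde D^L$,
\[
b^{-1}F(\Sigma,ab\tilde D^L)\leq F(\Sigma',\tilde D^L)\leq b\,F\big(\Sigma,\tilde D^L/(ab)\big).
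\]
As $(\Sigma',\tilde D^L)\to(\Sigma,D^L)$ we may let $a\to1$. This proves b). \hfill\IEEEQED

\subsection{Proof of Lemma \ref{lm:oh}}

Put $a=\sigma^2/(\sigma^2+2)$ and $u=\frac1kI(\bS;U_3|T)$. Then $\frac1kI(\bX_3;U_3|T)=u+r_3$. The vector $\bS-a\bX_3$ has independent Gaussian coordinates of variance $2a$, and it is independent of $(\bX_3,T,U_3)$. The entropy power inequality conditioned on $(T,U_3)$ gives
\[
\sigma^2{\rm e}^{-2u}\geq a^2(\sigma^2+2){\rm e}^{-2(u+r_3)}+2a .
\]
This is equivalent to ${\rm e}^{2u}\leq1+\frac{\sigma^2}2(1-{\rm e}^{-2r_3})$. Hence $u\leq\sigma^2r_3/2$, which gives the second assertion. \hfill\IEEEQED

\subsection{Proof of Lemma \ref{lm:core}}

The argument uses the product form (\ref{eq:prod}), much as the rectangle property is used in communication complexity \cite{bjks}. For $i=1,2$, consider the random probability measures
\[
f_i=P_{U_i|\bX_i,T},\qquad\bar f_i=P_{U_i|\bX_0,T}.
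\]
Let $\|\cdot\|_1$ be the total variation norm, normalized so that a probability measure has norm one. Since $f_i=P_{U_i|\bX_i,\bX_0,T}$, Pinsker's inequality gives
\begin{equation}
\E\|f_i-\bar f_i\|_1^2\leq2\,\E D(f_i\|\bar f_i)=2kr_i .
\label{eq:pins}
\end{equation}
For signed measures $\mu_1,\mu_2$, set
\[
\Gamma(\mu_1,\mu_2)=\iint\phi(T,u_1,u_2)\,\mu_1({\rm d}u_1)\,\mu_2({\rm d}u_2).
\]
This form is bilinear, and $|\Gamma(\mu_1,\mu_2)|\leq B\|\mu_1\|_1\|\mu_2\|_1$. By (\ref{eq:prod}), $\E[N_{1,t}\phi]=\E[N_{1,t}\Gamma(f_1,f_2)]$. We expand
\[
\Gamma(f_1,f_2)=\Gamma(f_1-\bar f_1,\bar f_2)+\Gamma(\bar f_1,f_2)+\Gamma(f_1-\bar f_1,f_2-\bar f_2).
\]

The first term is a function of $(\bX_0,\bX_1,T)$, which is independent of $N_{1,t}$. It contributes zero.

The second term is a function of $(\bX_0,\bX_2,T)$ and is bounded by $B$. Its contribution is therefore at most $B\,\E\big|\E[N_{1,t}|X_{0,t},X_{2,t}]\big|$ in absolute value. Given $X_{0,t}$, the variable $S_t$ has variance $v=(\sigma^{-2}+\tau^{-2})^{-1}\geq\tau^2/2$ and is independent of $N_{1,t}$. So $\E[N_{1,t}|X_{0,t},X_{2,t}]$ has mean zero and variance $\varepsilon^2/(v+\varepsilon^2)\leq2\varepsilon^2/\tau^2$. The contribution is at most $\sqrt2B\varepsilon/\tau$.

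For the third term, note that $N_{1,t}$ is independent of $\|f_1-\bar f_1\|_1$. By the Cauchy--Schwarz inequality and (\ref{eq:pins}), its contribution is at most
\[
B\Big(\E[N_{1,t}^2]\;\E\|f_1-\bar f_1\|_1^2\Big)^{1/2}\Big(\E\|f_2-\bar f_2\|_1^2\Big)^{1/2}\leq2kB\sqrt{r_1r_2}
\]
in absolute value. Adding the three bounds proves the lemma. \hfill\IEEEQED

\subsection{Proof of Lemma \ref{lm:quant}}

We use the strong functional representation lemma of Li and El Gamal \cite[Theorem 1]{le}, stated here in nats. If $X,Y$ take values in Polish spaces and $I(X;Y)<\infty$, then $Y$ can be represented as $g(X,Q)$, where $Q$ is independent of $X$, $Y$ is discrete given $Q$, and
\begin{equation}
H(Y|Q)\leq I(X;Y)+\log\Big(1+\frac{I(X;Y)}{\log2}\Big)+4\log2 .
\label{eq:sfrl}
\end{equation}
Set
\[
p=\frac34,\qquad\Delta=1-\frac{\sigma^2}{3m},\qquad\alpha=1-\frac\Delta{\sigma^2},\qquad\beta=\frac\alpha{pm},\qquad\nu=\frac\Delta\beta .
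\]
Then $\frac23\leq\Delta<1$ and $1-\sigma^{-2}<\alpha<1$.

Apply the representation to $\bS$ and the output of a channel that adds white Gaussian noise of variance $\nu$. Let $T_0=(Q_1,\ldots,Q_m)$ consist of independent copies of $Q$, independent of the sources, and put $\bY_j=g(\bS,Q_j)$. The vectors $\bY_j-\bS$ are then white Gaussian of variance $\nu$, and they are independent of each other and of $\bS$. We first prove the three inequalities for $\bY_j$ and then round.

{\it Entropy.} We have $I(\bS;\bY_j)\leq k\sigma^2/(2\nu)=m\sigma^2\alpha/(2p\Delta)\leq m\sigma^2$. Since $m\sigma^2>2$, (\ref{eq:sfrl}) gives
\[
H(\bY_j|Q_j)\leq I(\bS;\bY_j)+\ell,\qquad\ell=\log(32\sigma^2m).
\]
Let $A$ be a set of indices not containing $j$. Then $Q_j$ is independent of $\bY_A$, and $\bY_j\to\bS\to\bY_A$ is a Markov chain. Hence
\begin{align*}
H(\bY_j|\bY_A,T_0)&\leq H(\bY_j|\bY_A,Q_j)=H(\bY_j|Q_j)-I(\bY_j,Q_j;\bY_A)\\
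&\leq I(\bS;\bY_j)-I(\bY_j;\bY_A)+\ell=I(\bS;\bY_j|\bY_A)+\ell .
\end{align*}
For each value of $J$, sum this over the elements of $J$ by the chain rule. Then average over $J$, using $\E|J|=pm$ and Jensen's inequality:
\[
\frac1kH(\bY_J|J,T_0)\leq\frac12\E\log\Big(1+\frac{|J|\sigma^2}\nu\Big)+\frac{p\ell}m\leq\frac12\log\frac{\sigma^2}\Delta+\frac{p\ell}m<R_0+\frac{\sigma^2}{4m}+\frac\ell m .
\]
The last step uses $\frac12\log\frac1\Delta\leq\frac{1-\Delta}{2\Delta}\leq\frac{\sigma^2}{4m}$.

{\it Error.} The variable $\beta|J|$ has mean $\alpha$ and variance $\alpha^2/(3m)$. Therefore
\[
\frac1k\E\Big\|\bS-\beta\sum_{j\in J}\bY_j\Big\|^2=\sigma^2\E(1-\beta|J|)^2+\beta^2\nu\,\E|J|=\Delta+\frac{\sigma^2\alpha^2}{3m}<1 .
\]

{\it Lengths.} Almost surely $\bY_1,\ldots,\bY_m$ are linearly independent. Let $\Pi_j$ be the projection onto the orthogonal complement of $\bY_1,\ldots,\bY_{j-1}$. The vector $\bY_j-\bS$ is symmetric and independent of $(\bS,\Pi_j)$. By the triangle inequality,
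\[
\E\|\Pi_j\bY_j\|\geq\E\|\Pi_j(\bY_j-\bS)\|\geq\sqrt{\nu(k-j)}\geq\sqrt{\nu k/2}.
\]
The middle step holds because the norm of a standard Gaussian vector of dimension $k-j+1$ has variance at most one. Consequently
\[
\frac\beta k\sum_{j=1}^m\E\|\Pi_j\bY_j\|\geq\beta\sqrt{\frac\nu2}=\sqrt{\frac{\alpha\Delta}{2pm}}\geq\frac23\sqrt{\frac\alpha m}>\frac{20}3\theta_m .
\]

{\it Rounding.} For a positive integer $l$, obtain $\bV_j$ from $\bY_j$ by rounding each coordinate toward zero into the finite set $2^{-l}\mathbb Z\cap[-l,l]$. Assign $e_1,\ldots,e_m$ by the Gram--Schmidt procedure, with $\ip{\bV_j}{e_j}\geq0$. If $\bV_j$ lies in the span of $e_1,\ldots,e_{j-1}$, take any unit vector $e_j$ orthogonal to that span.

Since $\bV_j$ is a function of $\bY_j$, (\ref{eq:q1}) holds for every $l$. As $l\to\infty$, we have $\bV_j\to\bY_j$ almost surely and in $L^2$, and $\ip{\bV_j}{e_j}\to\|\Pi_j\bY_j\|$ almost surely. Hence (\ref{eq:q2}) holds for large $l$, and so does (\ref{eq:q3}) by Fatou's lemma. \hfill\IEEEQED

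\end{document}
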